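\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dS}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

\begin{document}

\title[Hypersurfaces with constant $\sigma_k$ curvature]
{Complete hypersurfaces with constant $\sigma_k$ curvature in Euclidean space and in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
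For $1\leq k\leq n-1$, we prove that every finite balanced network of segments and rays in $\R^{n+1}$ is a limit of complete, $k$-convex hypersurfaces with constant $\sigma_k$ curvature and bounded principal curvatures. This gives examples with any number of handles and any number $m\geq3$ of ends, embedded when $m\geq4$. For $n\geq3$, we also prove that a closed connected manifold embeds in $\dS^{n+1}$ as an $(n-1)$-convex hypersurface with constant $\sigma_{n-1}$ curvature if and only if it is a sphere or a connected sum of copies of $\dS^{n-1}\times\dS^1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\N$ be the Euclidean space $\R^{n+1}$ or the unit sphere $\dS^{n+1}$, where $n\geq2$. This paper concerns complete hypersurfaces $\M\subset\N$ whose principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ satisfy
\be\label{eq}
H_k:=\binom nk^{-1}\sigma_k(\kappa)=H^k,\qquad
\sigma_k(\kappa)=\sum_{i_1<\cdots<i_k}\kappa_{i_1}\cdots\kappa_{i_k},
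\ee
for a constant $H>0$. The case $k=1$ is that of constant mean curvature (CMC), and the case $k=2$ is that of constant scalar curvature. The equation is elliptic in the following class.

\begin{defi}
A hypersurface with a chosen unit normal is $k$-convex if $\sigma_j(\kappa)>0$ at every point for $j=1,\dots,k$.
\end{defi}

Ren, Wang and Xiao \cite{RWX} asked to what extent such hypersurfaces behave like CMC hypersurfaces. They worked in Minkowski space, where entire spacelike CMC hypersurfaces are convex by a theorem of Treibergs \cite{T}. They proved that an entire $(n-1)$-convex hypersurface with constant $\sigma_{n-1}$ curvature and bounded principal curvatures is convex as well. For existence results in that setting, see also \cite{WX,BS}.

Their question was modeled on the Riemannian theory. A closed embedded solution of \eqref{eq} in $\R^{n+1}$ or in a hemisphere is a round sphere, by work of Alexandrov, Ros, Korevaar and Montiel--Ros \cite{Ros,Kor,MR}. Recently Yau, You and Zhang \cite{YYZ} removed the embeddedness assumption for constant scalar curvature in $\R^{n+1}$, solving a problem of Yau; see also \cite{Li}. The corresponding statement for $k=1$ is false. Thus the equation is more rigid for $k\geq2$ than for $k=1$. One is led to ask whether this rigidity persists for complete hypersurfaces of $\R^{n+1}$ and for closed hypersurfaces of the whole sphere.

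For $k=1$ both classes are very large. This was discovered by Kapouleas \cite{Ka}, and the constructions were developed in \cite{MP,Ra,JP,Bu,BK} among other works. For $k\geq2$, the standard examples are rotation hypersurfaces \cite{Le,Pa}, products, and isoparametric hypersurfaces. We know of no earlier solution of \eqref{eq} in $\R^{n+1}$ with $k\geq 2$ and more than two ends. Gluing constructions exist for the intrinsic $\sigma_k$-Yamabe equation, under the restriction $2k<n$; see \cite{CM,MS}.

There are three difficulties in gluing solutions of \eqref{eq}. First, on a small neck the normalized curvature vector approaches the boundary of the cone in which the equation is elliptic. Second, a neck has two length scales, and the equation remains nonlinear in the whole region between them. Third, the cycles of the configuration have to close up. We overcome these difficulties for every $k\leq n-1$. The data of the construction are as follows.

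\begin{defi}
A network $\Gamma$ in $\N$ is a finite connected graph with at least one edge, with vertices $o_i^\circ\in\N$ and with a weight $a_e>0$ on each edge. An edge is either a geodesic segment joining two vertices, of length $\ell_e>0$ (and $\ell_e<\pi$ in the sphere), or a ray in $\R^{n+1}$ issuing from a vertex. The unit vectors $p^\circ_{ie}$ along which the edges leave a given vertex must be distinct and satisfy
\be\label{bal}
\sum_e a_e\,p^\circ_{ie}=0 .
\ee
The genus of $\Gamma$ is its first Betti number. We call $\Gamma$ well embedded if it is an embedded graph and all angles between edges at a vertex exceed $\pi/3$.

A network in $\dS^{n+1}$ is rigid if there is a compact group $G$ of isometries, acting on the weighted graph, with the following property: the only $G$-invariant infinitesimal displacement of the vertices that preserves all edge lengths to first order is zero.
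\end{defi}

Let $\Sigma_{g,m}$ be the connected sum of $\dS^n$ and $g$ copies of $\dS^{n-1}\times\dS^1$, with $m$ points removed. Let $D_\tau\subset\R^{n+1}$ be the periodic rotation hypersurface with $H_k=1$ and flux parameter $\tau>0$. We call it a Delaunay hypersurface; see Section \ref{del}.

\begin{theo}\label{main}
Let $1\leq k\leq n-1$. Let $\Gamma$ be any network in $\R^{n+1}$, or a rigid network in $\dS^{n+1}$, of genus $g$ and with $m$ rays. For every sufficiently small $\tau>0$ and every $H\geq H_0(\tau)$, there is a smooth, complete, properly immersed, $k$-convex hypersurface $\M_H$ which has bounded principal curvatures, satisfies \eqref{eq}, and is diffeomorphic to $\Sigma_{g,m}$. Moreover:
\begin{enumerate}
\item after dilation by $H$, the end corresponding to a ray $e$ converges exponentially in $C^2$ to a copy of $D_{\tau a_e}$ with axis parallel to $e$;
\item $\M_H\to\Gamma$ in the Hausdorff distance as $H\to\infty$;
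\item $\M_H$ is embedded if $\Gamma$ is well embedded.
\end{enumerate}
\end{theo}

In $\R^{n+1}$ no nondegeneracy, symmetry or integrality condition is imposed. We say that a connected hypersurface has Delaunay ends if, outside a compact set, it consists of finitely many ends, each converging in $C^2$ to half of a Delaunay hypersurface.

\begin{coro}\label{euc}
Let $1\leq k\leq n-1$, and consider $k$-convex hypersurfaces of $\R^{n+1}$ with $H_k=1$ and Delaunay ends.
\begin{enumerate}
\item For every $g\geq0$ and $m\geq3$ there is one diffeomorphic to $\Sigma_{g,m}$. It can be taken embedded if $m\geq4$ or $g=0$.
\item Distinct unit vectors $p_1,\dots,p_m$ are the directions of the ends of such a hypersurface if and only if $\sum a_jp_j=0$ for some $a_j>0$.
\item If $k=n-1\geq2$, every noncompact one is diffeomorphic to some $\Sigma_{g,m}$ with $m\geq2$.
\end{enumerate}
\end{coro}

In the sphere we obtain a complete topological classification for $\sigma_{n-1}$.

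\begin{theo}\label{sph}
Let $1\leq k\leq n-1$ and $g\geq0$. For every sufficiently large $H$, there is a closed, embedded, $k$-convex hypersurface of $\dS^{n+1}$ that satisfies \eqref{eq} and is diffeomorphic to $\Sigma_{g,0}$. If $k=n-1\geq2$, no other closed connected manifold has a $k$-convex embedding in $\dS^{n+1}$.

In particular, a closed connected $3$-manifold embeds in $\dS^4$ with constant scalar curvature greater than $6$ if and only if it is $\dS^3$ or a connected sum of copies of $\dS^2\times\dS^1$.
\end{theo}

\begin{rmk}
The range of $k$ is optimal, since a complete $n$-convex hypersurface bounds a convex body. The case $k=n-1$ shows that the hypotheses of the convexity theorem in \cite{RWX} allow arbitrarily complicated topology in Euclidean signature. The nonexistence statements in Corollary \ref{euc}(3) and Theorem \ref{sph} follow from \cite{HS,BH}; the existence statements are the contribution of this paper. We do not decide whether $\Sigma_{g,3}$ has such an embedding when $g\geq1$.
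\end{rmk}

\begin{rmk}
Joining spheres along a balanced graph and solving modulo a finite-dimensional space is the scheme of Kapouleas \cite{Ka}. Treating low and high spherical harmonics separately on a Delaunay end follows Mazzeo and Pacard \cite{MP}. Long Delaunay pieces are used to close cycles in the end-to-end constructions \cite{Ra,JP}. The main additional ingredient here is the weight of Section \ref{lin}. It solves the Jacobi equation for a fictitious harmonic between degrees one and two, and it controls all scales of all necks at once.
\end{rmk}

The paper is organized as follows. Section \ref{pre} recalls the linearized operator and the flux formula. Section \ref{del} describes the Delaunay hypersurfaces, and Section \ref{lin} inverts their Jacobi operator uniformly in the neck size. In Section \ref{glue} we solve \eqref{eq} up to finitely many obstructions. In Section \ref{bala} we remove the obstructions and prove Theorem \ref{main}. Corollary \ref{euc} and Theorem \ref{sph} are proved in Section \ref{exa}.

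\section{Preliminaries}\label{pre}

Let $\N_K$ be the simply connected $(n+1)$-dimensional space of constant curvature $K\in[0,1]$. For a hypersurface $X$ with unit normal $\nu$, we put $h_{ij}=\ip{\bar\nabla_i\nu}{e_j}$ in an orthonormal frame. We write $H_k[w]$ for the curvature $H_k$ of the normal graph $\exp_X(w\nu)$.

We use two standard facts \cite{Re,Ro}. The Newton tensor $T=(\sigma_k^{ij})$, where $\sigma_k^{ij}=\partial\sigma_k/\partial h_{ij}$, is divergence free. Also
\be\label{var}
\frac{d}{dt}\Big|_{t=0}\binom nkH_k[tw]=-\sigma_k^{ij}\big(w_{ij}+h_{il}h_{lj}w+K\delta_{ij}w\big).
\ee
On the unit sphere of $\R^{n+1}$, the linearization of $\frac nk(1-H_k[w])$ is therefore
\[
J=\Delta_{\dS^n}+n .
\]
Its kernel consists of the functions $\ip ax$ with $a\in\R^{n+1}$.

Next we recall the flux formula; compare \cite{KKS,Ro}. Let $Y$ be a Killing field and $\Sigma$ a compact piece of a hypersurface. For a component $\gamma$ of $\partial\Sigma$ with outward conormal $\mathbf n$, choose an $n$-chain $C_\gamma$ with boundary $-\gamma$, and set
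\[
F_Y(\gamma)=\frac1{k\binom nk}\int_\gamma\ip{T\mathbf n}{Y}-\int_{C_\gamma}\iota_Y\mathrm{vol}.
\]
The orientations are such that $\iota_Y\mathrm{vol}$ restricts to $\ip Y\nu\,dA$ on $\Sigma$. This form is closed, so the choice of $C_\gamma$ is irrelevant. Reversing the conormal changes the sign of $F_Y(\gamma)$. Since $\mathrm{div}(TY^\top)=-k\sigma_k\ip Y\nu$, Stokes' theorem gives
\be\label{flux}
\int_\Sigma(1-H_k)\ip Y\nu=\sum_{\gamma\subset\partial\Sigma}F_Y(\gamma).
\ee

Throughout, $1\leq k\leq n-1$, and $\alpha\in(0,1)$ is fixed. For a function $v(s,\omega)$ on part of $\R\times\dS^{n-1}$, we denote by $|v|_{j,s}$ its $C^{j,\alpha}$ norm on the part of its domain lying in $[s-1,s+1]\times\dS^{n-1}$. The symbol $\Delta$ denotes the Laplacian of $\dS^{n-1}$.

\section{Delaunay hypersurfaces}\label{del}

Around a geodesic of $\N_K$, called the axis, the metric is
\[
\frac{dr^2}{1-Kr^2}+r^2d\omega^2+(1-Kr^2)\,dz^2,\qquad\omega\in\dS^{n-1}.
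\]
Consider a rotation hypersurface with unit speed profile $(r(t),z(t))$, with $z_t>0$ and with normal pointing away from the axis. It has a principal curvature $\mu$ of multiplicity $n-1$, and a principal curvature $\lambda$ along the profile. With $c=r_t$ and $y=r\mu$, we have
\[
y=(1-Kr^2)z_t,\qquad c^2+y^2+Kr^2=1,\qquad y_t=\lambda c .
\]
It follows that $\big(r^n(\mu^k-1)\big)_t=nr^{n-1}c\,(H_k-1)$. We therefore take $\tau>0$ and set
\[
\mu=(1+\tau r^{-n})^{1/k},\qquad\lambda=\frac{dy}{dr}=q\mu,\qquad q=1-\frac nk\,\frac{\tau}{r^n+\tau}.
\]
Then $H_k=1$ and $1-\frac nk<q<1$. The Newton tensor has the eigenvalue $\binom{n-1}{k-1}\mu^{k-1}$ along the profile. Its other eigenvalues are $b$ times this one, where
\be\label{bdef}
b=\frac{n-k+(k-1)q}{n-1},\qquad\frac{n-k}{k(n-1)}\leq b\leq1 .
\ee
The positivity of this lower bound is where $k\leq n-1$ is essential. Differentiation gives
\be\label{qr}
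r\frac{dq}{dr}=(1-q)(n-k+kq),\qquad r\frac{d\lambda}{dr}=(n-1)b(1-q)\mu>0 .
\ee

So $y$ is a strictly convex function of $r$, tending to infinity as $r\to0$ and as $r\to\infty$. Suppose that $Kr^2+y^2$ takes values below $1$, which is true for small $\tau$. Then $r$ oscillates periodically between two simple zeros $r_-<r_+$ of $1-Kr^2-y^2$. The resulting hypersurface is the Delaunay hypersurface $D_{\tau,K}$, and we write $D_\tau=D_{\tau,0}$. The parallels $r=r_+$ are called bulges. The distance in $z$ between consecutive bulges is denoted by $Z_K(\tau)$. It is smooth in $(\tau,K)$.

We use the coordinate $s$ given by $ds=dt/r$, with $s=z=0$ at a bulge. Denoting $s$-derivatives by primes, we have
\be\label{ode}
r'=cr,\quad y'=qcy,\quad c'=-qy^2-Kr^2,\quad q'=(1-q)(n-k+kq)c .
\ee
Hence all derivatives of $\log r$, $\log y$, $c$ and $q$ are bounded independently of $\tau$ and $K$. The functions $r,y,q$ are even and periodic. Their period $S$ tends to infinity as $\tau\to0$. On any bounded interval of $s$, smooth dependence on parameters gives, in every $C^j$ norm,
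\be\label{sphere}
r=\sech s+O(\tau+K),\qquad z=\tanh s+O(\tau+K).
\ee

\begin{lemm}\label{dflux}
Let $\gamma$ be a parallel of $D_{\tau,K}$, with conormal in the direction of increasing $z$. Then $F_Y(\gamma)=|B^n|\,\tau\ip Y{\partial_z}$, where $|B^n|$ is the volume of the Euclidean unit $n$-ball and the inner product is taken at any point of the axis.
\end{lemm}

\begin{proof}
Averaging over $O(n)$, we may assume that $Y=\partial_z$. Then $\ip{\mathbf n}Y=y$. Spanning $\gamma$ by a disc on which $z$ is constant, we get
\[
F_Y(\gamma)=|B^n|\,(r^{n-1}\mu^{k-1}y-r^n)=|B^n|\,\tau.\qedhere
\]
\end{proof}

The next lemma says that a chain of spheres behaves like a stiff spring.

\begin{lemm}\label{period}
Let $Z=Z_0$. As $\tau\to0$, we have $Z\to2$ and $\tau\,dZ/d\tau\to0$. Moreover, $dZ/d\tau>0$ for all small $\tau$.
\end{lemm}

\begin{proof}
Put $\epsilon=\tau^{1/n}$ and $r=\epsilon R$. Then $y=\epsilon\bar y(R)$, where $\bar y=R(1+R^{-n})^{1/k}$ is strictly convex. Let $y_0$ be its minimum. For $t>y_0$, let $R_-<R_+$ be the solutions of $\bar y=t$, and put $W(t)=R_+-R_-$. For $t\leq y_0$, put $W(t)=0$. The function $W$ is concave on $(y_0,\infty)$, and $W(t)/t\to1$ as $t\to\infty$.

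Since $y/\sqrt{1-y^2}=\int_0^y(1-u^2)^{-3/2}du$, Fubini's theorem gives
\[
\frac Z2=\int_{r_-}^{r_+}\frac{y\,dr}{\sqrt{1-y^2}}
=\int_0^1\frac{\epsilon W(1/\epsilon)-\epsilon W(u/\epsilon)}{(1-u^2)^{3/2}}\,du .
\]
By dominated convergence, this tends to $\int_0^1(1-u)(1-u^2)^{-3/2}du=1$.

Let $E=W-t\,dW/dt$. The function $W$ is locally absolutely continuous, and it is smooth for $t>y_0$. So we may differentiate:
\be\label{dZ}
\frac12\frac{dZ}{d\epsilon}=\int_0^1\frac{E(1/\epsilon)-E(u/\epsilon)}{(1-u^2)^{3/2}}\,du .
\ee
For $t>y_0$, denote values at $R_\pm$ by subscripts, so that $q_-<0<q_+<1$. By \eqref{qr},
\[
E=R_+\Big(1-\frac1{q_+}\Big)-R_-\Big(1-\frac1{q_-}\Big),\qquad
t\frac{dE}{dt}=(n-1)\sum_\pm\frac{R_\pm b_\pm(1-q_\pm)}{|q_\pm|^3}.
\]
Thus $E$ is negative and increasing on $(y_0,\infty)$, and it is integrable near $y_0$. As $t\to\infty$, we have $1-q_+=O(R_+^{-n})$, $R_-\to0$ and $q_-\to1-\frac nk$. Hence $E\to0$ and $t\,dE/dt\to0$.

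It follows that \eqref{dZ} is bounded as $\epsilon\to0$, so $\tau\,dZ/d\tau\to0$. The integrand in \eqref{dZ} is positive for $u>\epsilon y_0$. Keeping only the range $u<2\epsilon y_0$, we obtain, for small $\epsilon$,
\[
\frac12\frac{dZ}{d\epsilon}\geq\epsilon y_0\big(3E(1/\epsilon)-E(2y_0)\big)>0.\qedhere
\]
\end{proof}

We now write the equation for normal graphs over $D_{\tau,K}$. Set
\[
\rho=r^n\mu^{k+1},\qquad P=\rho'/\rho=\big(n-k-1+(k+1)q\big)c,
\]
and
\[
\D v=v''+Pv'+b(\Delta+n-1)v+Kr^2(1-q)v .
\]

\begin{lemm}\label{nonlin}
There are $\epsilon_0,C>0$, depending only on $n,k,\alpha$, with the following property. Where $|v|_{2,s}\leq\epsilon_0r(s)$, we have
\be\label{NL}
\frac nk\,r\mu^{-k}\big(1-H_k[yv]\big)=\D v+Q(v),
\ee
where $Q(0)=0$ and
\be\label{Q}
|Q(v_1)-Q(v_2)|_{0,s}\leq\frac{C}{r(s)}\big(|v_1|_{2,s}+|v_2|_{2,s}\big)|v_1-v_2|_{2,s}.
\ee
The principal curvatures of the graph are $\mu\big((q,1,\dots,1)+O(|v|_{2,s}/r)\big)$.
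\end{lemm}

\begin{proof}
Put $B=(n-1)b$. By \eqref{var}, the linearization of $\frac nk(1-H_k[w])$ is $\mu^{k-1}r^{-2}$ times
\[
w''+(B-1)cw'+b\Delta w+\big(y^2(q^2+B)+Kr^2(1+B)\big)w .
\]
By \eqref{ode},
\[
y''/y=(1-q)(B+q)c^2+q^2c^2-q^2y^2-qKr^2 .
\]
Substitute $w=yv$ and divide by $y$. The coefficient of $v'$ becomes $(B-1+2q)c=P$. The coefficient of $v$ becomes
\[
B(c^2+y^2+Kr^2)+Kr^2(1-q)=B+Kr^2(1-q).
\]
This gives the linear part of \eqref{NL}.

For the remainder, write $\varphi=v/r$, so that $w=ry\varphi$. At a given point, dilate the metric by $1/r$. The ambient curvature becomes $Kr^2$. The second fundamental form and its covariant derivative become $y$ times bounded quantities. The $2$-jet of $w$ becomes $y$ times a linear function of the $2$-jet of $\varphi$ in $(s,\omega)$. By \eqref{ode}, all the coefficients involved are polynomials in the bounded variables $q,c,y,Kr^2$.

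The shape operator of a normal graph is a smooth function of the ambient curvature, the second fundamental form and its derivative, and the $2$-jet of $w$. It vanishes when all of these except the ambient curvature vanish. In the dilated metric it is therefore $y$ times a smooth function of $q,c,y,Kr^2$ and the $2$-jet of $\varphi$. In the original metric it is $\mu$ times that function. Hence $\mu^{-k}H_k[yv]$ is a smooth function of the same variables, and Taylor's formula proves the lemma.
\end{proof}

\section{Uniform estimates for the linearized equation}\label{lin}

The eigenvalues of $-(\Delta+n-1)$ on $\dS^{n-1}$ are $-(n-1),\,0,\,n+1,\dots$. Our weight solves the equation of a mode with eigenvalue $n$. We choose this number because $n-1<n<n+1$. In this section constants depend only on $n,k,\alpha$, and $\tau,K$ are small.

\begin{lemm}\label{weight}
There is a unique solution $\Phi$ on $[0,\infty)$ of
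\be\label{Phi}
\Phi''+P\Phi'=nb\,\Phi,\qquad\Phi(0)=1,\qquad\Phi(\infty)=0 .
\ee
It is positive and has the following properties.
\begin{enumerate}
\item $c_0\leq-\Phi'/\Phi\leq C_0$, with constants $c_0,C_0>0$.
\item $\Phi\leq C\tau^{-1/n}r$.
\item There are constants $\beta<1$ and $c_1>0$ such that, for any $\bar s>0$, we have $\Phi\geq c_1e^{-\beta s}$ on $[0,\bar s]$ once $\tau$ and $K$ are small in terms of $\bar s$.
\end{enumerate}
\end{lemm}

\begin{proof}
Uniqueness follows from the maximum principle. The function $u=-\Phi'/\Phi$ must solve
\[
u'=u^2-Pu-nb .
\]
Since $P$ is bounded and $b$ satisfies \eqref{bdef}, the right side is negative at a small constant $u=c_0$ and positive at a large constant $u=C_0$. So $[c_0,C_0]$ is invariant in backward time. We solve backward from $s=j$ and let $j\to\infty$. This gives a solution on $[0,\infty)$ with values in $[c_0,C_0]$, and proves existence and (1).

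For (2), the estimate is clear where $r\geq\tau^{1/n}$, since $\Phi\leq1$. By \eqref{Phi}, the function $-\rho\Phi'$ is decreasing, and by (1) it is comparable to $\rho\Phi$. Hence $\rho\Phi(s)\leq C\rho\Phi(\tilde s)$ whenever $\tilde s\leq s$. If $r(s)<\tau^{1/n}$, choose $\tilde s<s$ with $r(\tilde s)=\tau^{1/n}$. Since $\rho=(r^n+\tau)\mu$, we have $\rho(\tilde s)\leq4\tau$ and $\rho(s)\geq\tau\mu(s)$. Thus $\Phi(s)\leq C/\mu=Cr/y$. Finally, at $s$ we have $y\geq\tau^{1/k}r^{1-n/k}\geq\tau^{1/n}$.

For (3), fix $\beta\in(0,1)$ with $\beta^2+n\beta>n$. As $\tau,K\to0$, any locally uniform limit of $u$ takes values in $[c_0,C_0]$ and solves
\[
u'=u^2+n\tanh(s)\,u-n\quad\text{on }[0,\infty).
\]
For $s\geq s_*(n)$ and $u\geq\beta$, the right side is bounded below by a positive constant. The limit is bounded, so it is at most $\beta$ for $s\geq s_*$. This proves (3), with $c_1=\frac12e^{-C_0s_*}$.
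\end{proof}

We consider two kinds of intervals. For $I=[0,\infty)$, put $\Phi_I=\Phi$. For $I=[0,NS]$ with an integer $N\geq1$, put $\Phi_I(s)=\Phi(s)+\Phi(NS-s)$. By symmetry, $\Phi_I$ solves the differential equation in \eqref{Phi} in both cases. It also satisfies
\be\label{Phir}
\Phi_I\leq C\tau^{-1/n}r .
\ee
Define $\|v\|_{j,I}=\sup_{s\in I}|v|_{j,s}/\Phi_I(s)$.

\begin{lemm}\label{inverse}
There is a linear operator $\mathcal G$ such that $\D\mathcal Gf=f$ on $I\times\dS^{n-1}$ and
\[
\|\mathcal Gf\|_{2,I}\leq C\|f\|_{0,I}.
\]
The constant is independent of $\tau$, $K$ and $I$. The operator commutes with $O(n)$ and, for finite $I$, with the reflection $s\mapsto NS-s$.
\end{lemm}

\begin{proof}
The last term of $\D$ has operator norm $O(K)$. By a Neumann series, it suffices to invert $\D$ without this term. Assume $\|f\|_{0,I}=1$. Write $f=f_0+f_1+f_\perp$, according to spherical harmonics of degree $0$, degree $1$, and degree at least $2$.

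Let $\hat s$ be the midpoint of $I$, with $\hat s=\infty$ for the half-line, and put
\[
\mathcal Kf(s)=\int_{\hat s}^s\rho(\sigma)^{-1}\int_{\hat s}^\sigma\rho(\sigma_1)f(\sigma_1)\,d\sigma_1\,d\sigma .
\]
This operator inverts $\partial_s^2+P\partial_s$ and preserves positivity. Since $\rho\Phi_I'$ vanishes at $\hat s$,
\[
\mathcal K(b\Phi_I)=\frac{\Phi_I-\Phi_I(\hat s)}n\leq\frac{\Phi_I}n .
\]
In degree $1$ we take $v_1=\mathcal Kf_1$. In degree $0$ we solve
\[
v_0=\mathcal K\big(f_0-(n-1)bv_0\big).
\]
The right side is a contraction, with ratio $(n-1)/n$, for the norm $\sup|v_0|/\Phi_I$. Hence $|v_0|+|v_1|\leq C\Phi_I$. The equations then give the same bound for $|v_0|_{2,s}+|v_1|_{2,s}$.

In degrees at least $2$ we have $-(\Delta+n-1)\geq n+1$. So the Dirichlet problem with zero boundary values is coercive on every finite interval. Let $v$ be its solution with right side $f_\perp$, and let $U(s)=\|v(s,\cdot)\|_{L^2(\dS^{n-1})}$. Where $U>0$,
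\[
U''+PU'\geq(n+1)bU-Cb\Phi_I .
\]
At a positive maximum of $U/\Phi_I$, equation \eqref{Phi} gives $U''+PU'\leq nbU$. Therefore $U\leq C\Phi_I$. The operator is uniformly elliptic with uniformly bounded smooth coefficients, so Schauder estimates give $|v|_{2,s}\leq C\Phi_I(s)$.

On the half-line we take a limit of solutions on finite intervals. The limit is the only decaying solution with zero boundary values, by the maximum principle applied to $U$.
\end{proof}

\section{Existence of solutions to the modified equation}\label{glue}

We now fix a network $\Gamma$. Constants depend only on $n,k,\alpha$ and $\Gamma$, unless indicated otherwise.

\subsection{The approximate hypersurface}
Let $\tau$ be small and $0\leq K\leq\tau$. Suppose we are given the following data in $\N_K$.
\begin{itemize}
\item A point $o_i$ for each vertex.
\item A vector $\xi_{ie}\in T_{o_i}\N_K$ with $|\xi_{ie}|\leq\sqrt\tau$ for each edge $e$ at that vertex. We put $o_{ie}=\exp\xi_{ie}$.
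\item For each edge, a piece $X_e:I_e\times\dS^{n-1}\to\N_K$ of a copy of $D_{\tau_e,K}$, where $\tau_e\in[\tau a_e/2,2\tau a_e]$. For a segment, the piece consists of $N_e$ periods, from a bulge centered at $o_{ie}$ to a bulge centered at $o_{je}$. For a ray, it is half-infinite and starts at a bulge centered at $o_{ie}$.
\end{itemize}
Let $p_{ie}$ be the direction of the axis of $X_e$ at $o_{ie}$, parallel transported to $o_i$. We assume that the angles between the $p_{ie}$ are at least half of the corresponding angles in $\Gamma$. Near either end of an edge, $s$ is measured from that end. A cutoff function defined near the ends is extended by a constant over the middle.

Let $\dS_i$ be the unit sphere of $T_{o_i}\N_K$. For bounded $s$, we identify the point $(s,\omega)$ of the edge $e$ with
\[
x=(\sech s)\,\omega+(\tanh s)\,p_{ie}\in\dS_i ,
\]
where $\omega$ is parallel transported to $p_{ie}^\perp$. Fix $s_0>1$ such that the caps $\{s\geq s_0-1\}$ of the different edges at a vertex are disjoint. Remove the caps $\{s>s_0\}$ from the spheres, and attach the parts $\{s\geq s_0\}$ of the cylinders. This gives a manifold $M$. The notation $\{s\leq\bar s\}$ will include the remaining parts of the spheres.

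Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[
\chi_{ie}=\vartheta(s-s_0),\qquad\psi_i=1-\sum_e\chi_{ie}.
\]
Define $X_0:M\to\N_K$ by $X_0=X_e$ on $\{s\geq s_0+1\}$, and by
\[
X_0=\psi_ix+\sum_e\chi_{ie}X_e
\]
on $\{s\leq s_0+1\}$, in normal coordinates at $o_i$. In these coordinates the metric is Euclidean up to $O(K)$ on bounded sets. By \eqref{sphere}, on any region $\{s\leq\bar s\}$ and in every $C^j$ norm,
\be\label{X0}
X_0=x+\sum_e\chi_{ie}\xi_{ie}+O(\tau),
\ee
with constants that depend on $\bar s$ and $j$. The manifold $M$ is two-sided, hence orientable, and it is diffeomorphic to $\Sigma_{g,m}$.

For functions on $M$, define
\begin{align*}
\|w\|_{\mathcal X}&=\|w\|_{C^{2,\alpha}(\{s\leq s_0+4\})}+\max_e\|w/y\|_{2,I_e},\\
\|f\|_{\mathcal Y}&=\|f\|_{C^{0,\alpha}(\{s\leq s_0+4\})}+\max_e\|r\mu^{-k}f\|_{0,I_e}.
\end{align*}
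The weighted norms are taken over $\{s\geq s_0+1\}$. On the overlap, the two norms in each line are uniformly equivalent.

\subsection{The modified equation}
We look for a function $w$ and vectors $\zeta_{ie},\eta_i\in T_{o_i}\N_K$ such that
\be\label{mod}
\begin{aligned}
\mathcal F(w,\zeta,\eta):={}&\frac nk\big(1-H_k[w]\big)+\sum_{i,e}J\big(\chi_{ie}\ip{\zeta_{ie}-\xi_{ie}}x\big)\\
&+\sum_i\psi_i\ip{\eta_i}x=0 .
\end{aligned}
\ee
Here $H_k[w]$ refers to the normal graph over $X_0$. Both sums are supported in $\{s\leq s_0+1\}$, because $J\ip ax=0$.

\begin{prop}\label{solve}
For all sufficiently small $\tau$, equation \eqref{mod} has a solution with
\[
\|w\|_{\mathcal X}+|\zeta|+|\eta|\leq C\tau .
\]
Neither $C$ nor the threshold for $\tau$ depends on the data or on the $N_e$. The solution is equivariant under isometries. For fixed $\tau$, $K$, $N_e$, and fixed values of $\tau_e$ on the rays, it depends continuously on the data, with $w$ in the topology of $C^2_{\rm loc}$.
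\end{prop}

\begin{proof}
\emph{Step 1: the errors.} On $\{s\geq s_0+1\}$ we have $\mathcal F(0)=0$. On the rest of $M$, formula \eqref{X0} and the bound $|\xi|^2\leq C\tau$ give
\[
\frac nk\big(1-H_k[0]\big)=\sum J\big(\chi_{ie}\ip{\xi_{ie}}x\big)+O(\tau).
\]
The tangential part of the deformation does not contribute at first order, since $H_k$ is constant on the sphere. Thus
\be\label{err}
\|\mathcal F(0)\|_{\mathcal Y}\leq C\tau .
\ee
Write $\mathcal F=\mathcal F(0)+\hat L+\mathcal Q(w)$, where
\[
\hat L(w,\zeta,\eta)=Lw+\sum J\big(\chi_{ie}\ip{\zeta_{ie}}x\big)+\sum\psi_i\ip{\eta_i}x
\]
and $L$ is the linearization of the first term of \eqref{mod}. By \eqref{Q} and \eqref{Phir},
\be\label{quad}
\|\mathcal Q(w_1)-\mathcal Q(w_2)\|_{\mathcal Y}\leq C\tau^{-1/n}\big(\|w_1\|_{\mathcal X}+\|w_2\|_{\mathcal X}\big)\|w_1-w_2\|_{\mathcal X},
\ee
provided that $\tau^{-1/n}\|w_j\|_{\mathcal X}$ is small for $j=1,2$.

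\emph{Step 2: an approximate right inverse.} Let $\|f\|_{\mathcal Y}=1$. On each edge, extend $\vartheta(s-s_0-2)f$ by zero to $I_e\times\dS^{n-1}$, and put
\[
w_1=\vartheta(s-s_0-1)\,y\;\mathcal G\big(r\mu^{-k}\vartheta(s-s_0-2)f\big).
\]
By Lemmas \ref{nonlin} and \ref{inverse}, $\|w_1\|_{\mathcal X}\leq C$. The function $\tilde f=f-Lw_1$ is supported in $\{s\leq s_0+3\}$ and is bounded in $C^{0,\alpha}$. We regard it as a function on the spheres $\dS_i$.

The matrix $\int_{\dS_i}\psi_i\,x\otimes x$ is uniformly positive definite. So there is a unique $\eta_i$ for which $\tilde f-\psi_i\ip{\eta_i}x$ is orthogonal to $\ker J$. Let $u\perp\ker J$ solve
\[
Ju=\tilde f-\psi_i\ip{\eta_i}x\quad\text{on }\dS_i .
\]
Then $\eta_i$ is bounded, and $u$ is bounded in $C^{2,\alpha}$. On each cap $\{s>s_0+3\}$ we have $Ju=0$, so all derivatives of $u$ are bounded near $p_{ie}$. Put
\[
\zeta_{ie}=u(p_{ie})p_{ie}+\nabla u(p_{ie}),\qquad\tilde u=u-\sum_e\chi_{ie}\ip{\zeta_{ie}}x .
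\]
The function $\tilde u$ and its gradient vanish at $p_{ie}$. Therefore
\be\label{decay}
|\tilde u|_{2,s}\leq Ce^{-2s}.
\ee

Let $s_1>s_0+5$ be a constant to be chosen, and take $\tau$ small in terms of $s_1$. Define $w_2$ by cutting off $\tilde u$ with the factor $1-\vartheta(s-s_1)$ on each edge. For $s\leq s_1+2$, both $r$ and $y$ are comparable to $e^{-s}$. Hence \eqref{decay} and Lemma \ref{weight}(3) give $\|w_2\|_{\mathcal X}\leq C$, with $C$ independent of $s_1$.

Set $\mathcal Pf=(w_1+w_2,\zeta,\eta)$. By construction,
\[
\hat L\mathcal Pf-f=(L-J)w_2-\sum_{i,e}J\big(\vartheta(s-s_1)\tilde u\big).
\]
By \eqref{X0}, the first term has norm at most $C(s_1)\sqrt\tau$. The second is supported in $\{s_1\leq s\leq s_1+1\}$. In the coordinates $(s,\omega)$, the operator $J$ is $\cosh^2s$ times an operator with bounded coefficients. So, by \eqref{decay}, the second term is bounded in $C^{0,\alpha}$, and its $\mathcal Y$ norm is at most
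\[
Ce^{-s_1}/\Phi(s_1)\leq Ce^{-(1-\beta)s_1}.
\]
We first fix $s_1$ large and then take $\tau$ small. This gives
\be\label{par}
\|\mathcal P\|\leq C,\qquad\|\hat L\mathcal P-\mathrm{Id}\|\leq\tfrac14 .
\ee

\emph{Step 3: the fixed point.} Since $\tau^{1-1/n}\to0$, the estimates \eqref{err}, \eqref{quad} and \eqref{par} show that
\[
f\longmapsto f-\mathcal F(\mathcal Pf)
\]
is a contraction of a ball $\|f\|_{\mathcal Y}\leq C_1\tau$, and also of the ball of twice that radius. Its fixed point gives the solution $\mathcal Pf$. Each step of the construction commutes with isometries, so the solution is equivariant.

Finally, consider a convergent sequence of data. The corresponding fixed points are bounded in $\mathcal Y$, so a subsequence converges locally uniformly in the coordinates $x$ and $(s,\omega)$. Each step in the definition of $\mathcal P$ is an explicit formula or a uniquely solvable linear problem, with uniform Schauder bounds and with coefficients depending continuously on the data. Hence the functions $w$ converge in $C^2_{\rm loc}$, the vectors $\zeta,\eta$ converge, and the limit is a fixed point for the limiting data. Uniqueness of the fixed point proves continuity.
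\end{proof}

\section{Balancing and embeddedness}\label{bala}

In this section we prove Theorem \ref{main}. We fix a small $\tau$ and let $H\to\infty$. Dilate the metric of $\N$ by the factor $H$. Equation \eqref{eq} becomes $H_k=1$ in $\N_K$, where $K=0$ or $K=H^{-2}$. We write $Z=Z_0$ and $\dot Z=dZ/d\tau$.

\subsection{Choice of the data}
Let $\mathcal V$ be the following space of displacements $u=(u_i)$ of the vertices. In $\R^{n+1}$, it consists of those which vanish at one chosen vertex $i_0$. In $\dS^{n+1}$, it consists of the $G$-invariant ones. For $u\in\mathcal V$ with $|u|\leq\delta$, put $o_i=\exp_{o_i^\circ}u_i$, and let $\ell_e(u)$ be the new edge lengths. These quantities are measured in the original metric. We identify the tangent spaces at $o_i$ and $o_i^\circ$ by parallel transport.

For each segment, put
\[
N_e=\lfloor H\ell_e/Z(\tau a_e)\rfloor .
\]
By Lemma \ref{period}, if $\delta=\delta(\tau)$ is small, the equation
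\[
Z(\theta_e(u))=Z(\tau a_e)\,\ell_e(u)/\ell_e
\]
defines a smooth function $\theta_e(u)$ with values in a compact subset of $(\tau a_e/2,2\tau a_e)$. It satisfies $\theta_e(0)=\tau a_e$.

Now take vectors $\xi_{ie}$ with $|\xi_{ie}|\leq\sqrt\tau$ in the dilated metric. In the spherical case we take them $G$-invariant. For a segment, the axis of $X_e$ is the geodesic from $o_{ie}$ to $o_{je}$, and $\tau_e$ is defined by
\[
N_eZ_K(\tau_e)=\mathrm{dist}(o_{ie},o_{je}).
\]
Since $Z_K\to Z$ in $C^1_{\rm loc}$, this determines $\tau_e$ continuously for large $H$. Moreover, $\tau_e\to\theta_e(u)$ uniformly in $(u,\xi)$ as $H\to\infty$. For a ray, the axis starts at $o_{ie}$ and is parallel to the ray, and $\tau_e=\tau a_e$.

Proposition \ref{solve} now gives $(w,\zeta,\eta)$ as continuous functions of $(u,\xi)$. We will choose $(u,\xi)$ so that $\zeta=\xi$ and $\eta=0$.

\subsection{The forces}
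On the graph of $w$, let $\gamma_{ie}$ be the middle section of the cylinder $e$ if $e$ is a segment. If $e$ is a ray, let it be any section with $s>s_0+1$. The conormal points away from the vertex $i$. For $a\in T_{o_i}\N_K$, let $Y_a$ be the Killing field with $Y_a(o_i)=a$ and $\bar\nabla Y_a(o_i)=0$. Define the force $\mathbf B_i(u,\xi)$ by
\[
\ip{\mathbf B_i}a=|B^n|^{-1}\sum_eF_{Y_a}(\gamma_{ie}).
\]

On a ray we have $H_k=1$, and $w$ decays. By \eqref{flux} and Lemma \ref{dflux}, a ray contributes exactly $\tau a_ep^\circ_{ie}$. On the middle section of a segment, $w$ tends to zero in $C^2$ as $H\to\infty$, by Lemma \ref{weight}(1). Hence, uniformly in $(u,\xi)$,
\be\label{limit}
\mathbf B_i\longrightarrow-\nabla_{o_i}\mathcal E\qquad\text{as }H\to\infty .
\ee
Here
\[
\mathcal E=\sum_{\rm segments}\mathcal E_e(\ell_e(u))-\sum_{\rm rays}\tau a_e\ip{p^\circ_{ie}}{u_i},
\]
and $\mathcal E_e$ is a primitive of $\theta_e$, regarded as a function of the length.

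By \eqref{bal}, $u=0$ is a critical point of $\mathcal E$. The Hessian there is
\[
\nabla^2\mathcal E=\tau\sum_{\rm segments}a_e\left(\nabla^2\ell_e+\frac{Z(\tau a_e)}{\ell_e\,\tau a_e\dot Z(\tau a_e)}\,d\ell_e\otimes d\ell_e\right).
\]
We claim that it is positive definite on $\mathcal V$. By Lemma \ref{period}, the coefficient of $d\ell_e\otimes d\ell_e$ is positive and tends to infinity as $\tau\to0$. In the sphere, rigidity therefore proves the claim for small $\tau$. In $\R^{n+1}$, the form $\nabla^2\ell_e$ is positive on the component of $u_i-u_j$ normal to $e$, and $d\ell_e$ measures the tangential component. So each summand is nonnegative and vanishes only if $u_i=u_j$. The graph is connected and $u_{i_0}=0$, so the claim follows.

Decreasing $\delta$, we obtain $\ip{\nabla\mathcal E(u)}u>0$ for $0<|u|\leq\delta$ in $\mathcal V$. Consider the continuous map
\[
(u,\xi)\longmapsto\big(-\mathbf B(u,\xi),\ \xi-\zeta(u,\xi)\big).
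\]
In $\R^{n+1}$ we omit the component $\mathbf B_{i_0}$. In the sphere, equivariance shows that the map takes $G$-invariant values. For large $H$, \eqref{limit} gives $\ip{-\mathbf B}u>0$ when $|u|=\delta$. Since $|\zeta|\leq C\tau$, we also have $\ip{\xi_{ie}-\zeta_{ie}}{\xi_{ie}}>0$ when $|\xi_{ie}|=\sqrt\tau$. The linear homotopy to the identity thus has no zero on the boundary of the domain. By degree theory, the map has a zero. By \eqref{limit}, its component $u$ tends to $0$ as $H\to\infty$.

In $\R^{n+1}$, the two fluxes through each middle section cancel. Hence $\sum_i\mathbf B_i=\tau\sum_{\rm rays}a_ep^\circ_{ie}$, and this vanishes by summing \eqref{bal} over the vertices. So $\mathbf B_{i_0}=0$ as well.

\subsection{The solution}
At the zero just found, $\zeta=\xi$, and equation \eqref{mod} reads
\[
\frac nk(1-H_k)=-\sum_i\psi_i\ip{\eta_i}x .
\]
Apply \eqref{flux} with $Y=Y_{\eta_i}$ to the piece around the vertex $i$ bounded by the sections $\gamma_{ie}$. Since $\mathbf B_i=0$, we get
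\[
\int\psi_i\ip{\eta_i}x\ip{Y_{\eta_i}}\nu=0 .
\]
On the support of $\psi_i$ we have $\ip{Y_{\eta_i}}\nu=\ip{\eta_i}x+O(\sqrt\tau\,|\eta_i|)$. For small $\tau$ this forces $\eta_i=0$. Thus the graph of $w$ satisfies $H_k=1$ everywhere.

On the cylinders, write $w=ry\varphi$. By \eqref{Phir},
\be\label{small}
|\varphi|_{2,s}\leq C\tau^{1-1/n}.
\ee
For $j<k$ we have
\[
\sigma_j(q,1,\dots,1)=\binom nj\frac{n-j+jq}{n}\geq\binom nj\Big(1-\frac jk\Big)>0 .
\]
Together with Lemma \ref{nonlin} and $H_k=1$, this shows that the graph is $k$-convex on the cylinders, with bounded principal curvatures. Elsewhere it is $C^2$ close to a unit sphere. The equation is therefore elliptic, and the graph is smooth by Schauder theory.

On a ray, $w$ decays exponentially. This proves (1), as well as completeness and properness. In the original metric, the graph is at Hausdorff distance $O(1/H)$ from the network displaced by $u$. This proves (2).

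\subsection{Embeddedness}
Assume that $\Gamma$ is well embedded. On a cylinder, the normal geodesics keep $\omega$ fixed. They change $r$ and $z$ by $w$ times smooth bounded functions. By \eqref{small}, the new value of $r$ is positive, and the new value of $z$ has $s$-derivative $ry(1+o(1))>0$ as $\tau\to0$. So the part $\{s\geq s_0+1\}$ of each cylinder is embedded.

Call the closed unit balls centered at the centers of the bulges of $X_e$, other than those at its ends, the beads of $e$. If two unit vectors $p,\tilde p$ make an angle greater than $\pi/3$, then $|2jp-2\tilde\jmath\tilde p|$ exceeds $2$ by a definite amount for all integers $j,\tilde\jmath\geq1$. Recall also that $Z\to2$ and that $\Gamma$ is embedded. Hence, for small $\tau$ and large $H$, beads of different edges are separated by a distance $d>0$ independent of $\tau$. After decreasing $d$, the beads of $e$ are also at distance at least $d$ from the unit spheres about the vertices, once the caps $\{s>s_0+1\}$ of $e$ are removed.

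Choose $\bar s$ large, then $\tau$ small, then $H$ large. By \eqref{sphere} and $Z\to2$, the part $\{s\geq\bar s\}$ of the cylinder $e$ lies within $d/3$ of the beads of $e$. The part $\{s\leq\bar s\}$ around a vertex is $C^1$ close to the unit sphere, so it is embedded. Two points with the same image must therefore lie in the same cylinder or in the same vertex part, and so they coincide. This proves (3) and completes the proof of Theorem \ref{main}.\qed

\section{Construction of examples}\label{exa}

\begin{proof}[Proof of Corollary \ref{euc}]
(1) By Theorem \ref{main} and dilation, it suffices to find networks with the required genus and number of rays. Three rays of equal weight at angles $2\pi/3$ give a well embedded network with $(g,m)=(0,3)$.

For $m=4$, let $f(t)=1+\epsilon t^2$ with $\epsilon>0$ small. Take the vertices $(j,\pm f(j))$, $0\leq j\leq g$, in a plane. Join consecutive vertices with the same sign by segments whose weights equal their lengths. At the four extreme vertices, add rays through the points $(-1,\pm f(-1))$ and $(g+1,\pm f(g+1))$. The weight of each such ray is the distance from its vertex to that point. The resulting force at $(j,\pm f(j))$ is $(0,\pm2\epsilon)$. It is balanced by a vertical segment of weight $2\epsilon$ joining these two vertices. This ladder has genus $g$ and is well embedded for small $\epsilon$.

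To add an end, cut a ray at an interior point. Replace its unbounded part by two rays of the same weight, so that the three angles at the new vertex are $2\pi/3$. Rotate the new pair about the old ray inside a three-dimensional subspace. All but finitely many positions avoid the other edges. This gives well embedded networks for all $g\geq0$ and $m\geq4$.

For $m=3$ and $g\geq1$, start with three rays and repeat the following operation $g$ times. Take a trivalent vertex, placed at the origin, with noncollinear forces $F_j=a_jp_j$. Cut its edges at the points $x_j=tF_j$, with $t>0$ small. Replace the inner tripod by the triangle $x_1x_2x_3$, with weights $|x_j-x_l|/(3t)$. Since $\sum_{l\neq j}(x_l-x_j)=-3tF_j$, the new vertices are balanced. The genus increases by one.

(2) Sufficiency follows from Theorem \ref{main}, applied to a network with one vertex. Conversely, $k$-convexity implies that the normal points away from the axis on each end. Formula \eqref{flux} and Lemma \ref{dflux} then give $\sum\tau_jp_j=0$, where the $\tau_j>0$ are the parameters of the ends.

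(3) The same identity excludes $m=1$. An $(n-1)$-convex hypersurface is strictly two-convex, that is, $\kappa_j+\kappa_l>0$ for $j\neq l$. Near a bulge a Delaunay hypersurface is strictly convex. So we can cut each end near a distant bulge and close it with a convex cap, preserving two-convexity. Huisken and Sinestrari \cite{HS} proved that a closed, connected, two-convex hypersurface immersed in $\R^{n+1}$, $n\geq3$, is diffeomorphic to $\dS^n$ or to a finite connected sum of copies of $\dS^{n-1}\times\dS^1$. Removing the caps gives $\Sigma_{g,m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sph}]
For $g=0$, take geodesic spheres. For $g\geq1$, we give a well embedded rigid network of genus $g$ in a great sphere $\dS^2\subset\dS^{n+1}$. The group $G$ consists of all isometries that preserve $\dS^2$, its pair of poles, and the weighted network. It contains the group $O(n-1)$ that fixes $\dS^2$ pointwise. So invariant displacements are tangent to $\dS^2$.

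For $1\leq g\leq3$, take $g+1$ equally spaced meridians of equal weight, with vertices at the poles and on the equator. The angles are at least $\pi/2$. The stabilizer of each vertex fixes no nonzero tangent vector, so the network is rigid.

For $g\geq4$, let $N=g-1\geq3$. Place vertices at latitudes $\pm\pi/4$ and longitudes $2\pi j/N$. Join consecutive vertices of equal latitude by geodesic segments of weight $1$. This gives two regular spherical polygons, with interior angle $2\theta\in(\pi/3,\pi)$. Join vertices of equal longitude by meridian segments of weight $2\cos\theta$. Then \eqref{bal} holds, and the angles at each vertex are $2\theta$, $\pi-\theta$ and $\pi-\theta$. There are $2N$ vertices and $3N$ edges, so the genus is $N+1=g$. An invariant displacement can only change the latitude, and this changes the lengths of the meridian segments to first order. So the network is rigid. Theorem \ref{main} now gives the existence statement.

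Conversely, let $n\geq3$, and let $\M\subset\dS^{n+1}$ be closed, connected, embedded and $(n-1)$-convex. Then $\M$ is the strictly two-convex boundary of a compact domain. Brendle and Huisken \cite{BH} proved that a compact Riemannian manifold of dimension at least four, with nonnegative sectional curvature and nonempty strictly two-convex boundary, is diffeomorphic to a $1$-handlebody. Our domain is orientable, so $\M$ is diffeomorphic to $\Sigma_{g,0}$ for some $g$.

Finally, for $n=3$ the scalar curvature is $6+2\sigma_2$. If it exceeds $6$, then $\sigma_1^2\geq2\sigma_2>0$. So the hypersurface is $2$-convex for one choice of normal, and the last assertion follows.
\end{proof}

\end{document}
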